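\documentclass[11pt]{amsart}
\usepackage[text={450pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\ab}{\overline{\mathbf{a}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\inn}{\text{ in }}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

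\begin{document}

\title{Disconnection by level sets of the $\nabla\phi$ interface model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the level sets $\{\phi\geq h\}$ of the $\nabla\phi$ interface model with a uniformly convex potential in dimensions $d\geq3$. For every $h$ below the percolation threshold $h_*$, we determine the exact exponential rate of the probability that the level set fails to connect a box of size $N$ to the boundary of a larger box. The rate is $\frac12\ab(h_*-h)^2N^{d-2}$ times the capacity of the cube, where $\ab$ is the homogenized coefficient of the model. This extends a formula known for the Gaussian free field. As a main step, we prove that local uniqueness holds in the whole supercritical phase, as conjectured by Rodriguez. Both proofs rest on the linear parabolic equation solved by the difference of two coupled Langevin dynamics.
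\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Description of the model and main results}
The level sets of a massless interface in dimension $d\geq3$ form a percolation model whose correlations decay like $|x-y|^{2-d}$. Because of this slow decay, the cheapest way to cut a large box off from the infinite cluster is to push the interface down on a macroscopic region. The cost is a capacity and not an area. This is precisely understood for the Gaussian free field, and the present article treats anharmonic interfaces.

Fix $d\geq3$ and an even potential $V\in C^2(\R)$ such that
\begin{equation}\label{eq:V}
0<c_-\leq V''\leq c_+<\infty,\qquad V''\text{ is H\"older continuous on }\R.
\end{equation}
For a finite set $\Lambda\subset\Z^d$ and an external field $\eta$, let $\mu^\eta_\Lambda$ be the probability measure on functions vanishing outside $\Lambda$ with density proportional to
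\[
\exp\Big(-\sum_{e}V(\nabla\phi(e))+\sum_{x\in\Lambda}\eta(x)\phi(x)\Big),
\]
where $e$ ranges over the unoriented edges meeting $\Lambda$. We omit $\eta$ when it vanishes. Let $B_n:=[-n,n]^d\cap\Z^d$, and let $\partial B_n$ be its inner boundary. The measures $\mu_{B_n}$ converge to a Gibbs measure $\mu$, and $\phi$ denotes a field of law $\mu$. By a theorem of Naddaf and Spencer \cite{NS}, $\phi$ rescales to a Gaussian field with covariance $(-\ab\Delta)^{-1}$, for a constant $\ab>0$.

Set $\omega_h:=\{x:\phi(x)\geq h\}$. We write $S\lra T$ in $\omega$ if a nearest-neighbor path contained in $\omega$ joins $S$ to $T$. The critical level
\[
h_*:=\inf\{h:\P[0\lra\infty\inn\omega_h]=0\}
\]
is finite \cite{Rod}. Finally, let $\capa:=\inf\int_{\R^d}|\nabla u|^2$, the infimum being over $u\in C_c^\infty(\R^d)$ with $u\geq1$ on $[-1,1]^d$.

\begin{theorem}[Cost of disconnection]\label{t.disc}
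For every $h<h_*$ and every $M>1$,
\[
\lim_{N\to\infty}\frac1{N^{d-2}}\ln\P\big[B_N\nlra\partial B_{MN}\inn\omega_h\big]=-\frac{\ab}{2}\,(h_*-h)^2\capa.
\]
\end{theorem}

The potential thus enters only through the two numbers $\ab$ and $h_*$. To obtain the true critical level in this formula, one must know that the model is well behaved at every level below $h_*$. This is our second result.

\begin{theorem}[Local uniqueness in the supercritical phase]\label{t.lu}
For every $h<h_*$ there exist $C,c>0$ such that, for every $N\geq1$, the following hold with probability at least $1-Ce^{-N^c}$:
\begin{itemize}
\item \emph{Existence:} $\omega_h\cap B_N$ has a cluster of diameter at least $N/5$.
\item \emph{Uniqueness:} any two clusters of $\omega_h\cap B_N$ of diameter at least $N/10$ are connected in $\omega_h\cap B_{2N}$.
\end{itemize}
In particular, $\P[0\lra\partial B_N,\ 0\nlra\infty\inn\omega_h]\leq Ce^{-N^c}$.
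\end{theorem}

The exponent $c$ that we obtain is not optimal, and nothing is claimed at $h=h_*$.

\subsection{Related results}

\subsubsection{Gaussian fields}
Level-set percolation for the Gaussian free field goes back to Bricmont, Lebowitz and Maes \cite{BLM}, and its phase transition was established in all dimensions by Rodriguez and Sznitman \cite{RS}. Sznitman \cite{Szn} proved upper and lower bounds of capacity order for the disconnection probability, in terms of two auxiliary critical levels. Nitzschner \cite{Nit} treated general shapes. Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS} then showed that all these levels coincide, which gives Theorems \ref{t.disc} and \ref{t.lu} for quadratic $V$.

Muirhead \cite{Mui} proved subcritical sharpness for a large class of strongly correlated Gaussian fields, and Severo \cite{Sev} treated both phases under fast decay of correlations. Disconnection for the free field with random conductances was studied by Chiarini and Nitzschner \cite{CN}. See also \cite{CMN} for recent work on disconnection in strongly correlated models.

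\subsubsection{Anharmonic interfaces}
The closest earlier work is that of Rodriguez \cite{Rod}. He proved a decoupling inequality for $\mu$ and introduced finite levels $h_-\leq h_*\leq h_+$. Below $h_-$ local uniqueness holds, and the infinite cluster satisfies a shape theorem and a quenched invariance principle. Above $h_+$ connectivity decays as a stretched exponential. The equality of these levels is stated there as a conjecture. Theorem \ref{t.lu} gives $h_-=h_*$. The subcritical bound that we also need for Theorem \ref{t.disc} (Proposition \ref{p.sub}) gives $h_+=h_*$. We do not know of earlier asymptotics for disconnection with a non-quadratic potential.

\subsection{Strategy of the proofs}
Our starting point is the method used by Dario \cite{Dar} to prove convergence of the thermodynamic limit for random-field surfaces, which builds on a coupling of Funaki and Spohn \cite{FS}. Two Langevin dynamics driven by the same noise differ by a solution of a \emph{linear} uniformly parabolic equation. The estimates of De Giorgi, Nash and Moser therefore bound this difference for every realization of the noise.

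\subsubsection{Disconnection}
We couple the interface with one subject to a smooth external field of size $N^{-2}$. The difference is bounded and H\"older continuous on scale $N$, so its gradient is uniformly small. Linear response is then accurate, although the relative entropy is of order $N^{d-2}$. This replaces the Gaussian shift formula. The change of measure in the lower bound, and the projection of columns in the upper bound, follow Sznitman \cite{Szn}.

\subsubsection{Local uniqueness}
We run the dynamics in cubes of all dyadic sizes, from large to small. This writes $\phi$ as a monotone function of independent Gaussian blocks. The same linear equation shows that a block of size $L$ acts on the field with Lipschitz constant $L^{-\beta}$.

We then follow the plan of \cite{DGRS}. If disconnection were polynomially likely at some level below $h_*$, the model could be compared with a finite-range one, for which this is impossible. The comparison in \cite{DGRS} relies on a multiscale bridging construction. We replace it by Lemma \ref{l.abs}, which combines positive association with Gaussian isoperimetry. Isoperimetry is used in a related way in \cite{Mui}. For the finite-range model, we use a variant of the mid-ball exploration of Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. Large clusters are then merged as in Benjamini and Tassion \cite{BT}.

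\subsection{Organisation of the article}
Section \ref{s.prelim} lists the results that we quote. Section \ref{s.disc} deduces Theorem \ref{t.disc} from Theorem \ref{t.lu} and Proposition \ref{p.sub}. Section \ref{s.rep} builds the multiscale representation and proves that proposition. Section \ref{s.lu} proves Theorem \ref{t.lu}.

\subsection{Convention for constants}
Positive constants $C,c,\alpha$ can change between occurrences. They may depend on $d$, on $V$ and on the levels and parameters fixed in the argument at hand. They never depend on the scales.

\section{Notation and preliminary results}\label{s.prelim}

\subsection{Notation}
Distances on $\Z^d$ are measured in the supremum norm, and $B(x,r):=x+B_r$. Two sites are $*$-adjacent if they are at distance one. The sites of a configuration $\omega\subset\Z^d$ are called open. We let $G$ be the Green function of the discrete Laplacian. For functions or measures on $\R^d$ we put $\cE(f,g):=\int g\,(-\Delta)^{-1}f$. Recall that $1/\capa$ is the minimum of $\cE(m,m)$ over probability measures $m$ on $\partial[-1,1]^d$.

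A \emph{test function} is a bounded, compactly supported, almost everywhere continuous function $f$ on $\R^d$. We write
\[
\langle f,\phi\rangle_N:=N^{-d}\sum_x f(x/N)\phi(x).
\]

\subsection{Preliminary results}

\subsubsection{Langevin dynamics}
The dynamics in a finite set $\Lambda$ is
\begin{equation}\label{eq:lang}
dX_t(x)=\sum_{y\sim x}V'(X_t(y)-X_t(x))\,dt+\eta(x)\,dt+\sqrt2\,dW_t(x),\qquad x\in\Lambda,
\end{equation}
with $X_t$ frozen outside $\Lambda$. It preserves the Gibbs measure with the corresponding boundary condition. Let $X,X'$ be solutions with fields $\eta,\eta'$ and the same Brownian motions. Their difference $w$ solves
\begin{equation}\label{eq:lin}
\partial_tw=\nabla\cdot\a\nabla w+\eta-\eta',\qquad \a:=\int_0^1V''(\nabla X'+s\nabla w)\,ds\in[c_-,c_+].
\end{equation}
Shifting $W$ by $\int_0^\cdot k$ amounts to adding the time-dependent field $\sqrt2k$.

\subsubsection{Parabolic regularity}
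The following bounds hold for every time-dependent environment with values in $[c_-,c_+]$; see \cite[Appendix B]{GOS} and \cite{DD}. The Dirichlet heat kernel of any set satisfies
\begin{equation}\label{eq:nash}
0\leq P_{s,t}(x,y)\leq C(1+t-s)^{-d/2}\exp\big(-c|x-y|/\sqrt{1+t-s}\big).
\end{equation}
Its integral over $s<t$ is thus at most $C(1+|x-y|)^{2-d}$. If $u$ solves $\partial_tu=\nabla\cdot\a\nabla u$ in $(t-\rho^2,t]\times B(x,\rho)$, then
\begin{equation}\label{eq:holder}
|u(t,x)-u(t,y)|\leq C(|x-y|/\rho)^{\alpha}\sup|u|\qquad\text{for }y\in B(x,\rho).
\end{equation}

\subsubsection{The infinite-volume measure}
For the construction of $\mu$ we refer to \cite[Section 9]{Fun} and \cite[Section 6]{DD}. It satisfies the Dobrushin--Lanford--Ruelle (DLR) equations. It is invariant under $\phi\mapsto-\phi$ and under the automorphisms of $\Z^d$, because the limit does not depend on the centers of the boxes. For the gradient, this last fact is the argument of \cite[Section 3]{Dar} without external field. The heights are determined by the gradient, since spatial averages tend to zero by \eqref{eq:BL} below.

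Under $\mu$ and under each $\mu_\Lambda^\eta$, local Lipschitz $C^1$ functions $F$ satisfy the Brascamp--Lieb inequality \cite{BL}
\begin{equation}\label{eq:BL}
\Var F\leq c_-^{-1}\,\E\sum_{x,y}\partial_xF\,G(x,y)\,\partial_yF.
\end{equation}
If a local function $F$ is $1$-Lipschitz for the norm $\|\nabla\cdot\|_{2}$, then $\E e^{t(F-\E F)}\leq e^{t^2/2c_-}$ \cite{Led}.

The central limit theorem of \cite{NS,GOS} gives, for test functions $f,g$,
\begin{equation}\label{eq:NS}
N^{d-2}\Cov_\mu\big(\langle f,\phi\rangle_N,\langle g,\phi\rangle_N\big)\longrightarrow\cE(f,g)/\ab.
\end{equation}
It is proved there for divergences of smooth compactly supported vector fields. These are dense for $\cE$, so \eqref{eq:BL} extends it to all test functions.

\subsubsection{Product spaces}
Let $A$ have Gaussian measure $p$, and let $A_t$ be its enlargement by the Cameron--Martin ball of radius $t$. Borell's inequality \cite{Bor} states that $A_t$ has measure at least $\Phi(\Phi^{-1}(p)+t)$, with $\Phi$ the normal distribution function. In particular Cameron--Martin Lipschitz functions have Gaussian concentration, and
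\begin{equation}\label{eq:borell}
\P[A_t]\geq p+c\,t\,p(1-p)\qquad\text{for }0\leq t\leq1.
\end{equation}

Suppose that an event $A$, depending on finitely many independent variables $Z_i$, is decided by an algorithm which reveals $Z_i$ with probability $\delta_i$. The OSSS inequality \cite{OSSS}, which is valid on arbitrary product spaces, states that
\begin{equation}\label{eq:osss}
\Var\1_A\leq2\sum_i\delta_i\,\E\Var\big(\1_A\mid(Z_j)_{j\neq i}\big).
\end{equation}

\section{The cost of disconnection}\label{s.disc}

In this section we prove Theorem \ref{t.disc}, taking Theorem \ref{t.lu} and Proposition \ref{p.sub} for granted. Section \ref{ss.field} studies the response to a weak external field, and the next two subsections give the two bounds. We write $\gamma:=h_*-h$, and $\cD_N$ for the disconnection event.

\subsection{A coupling with a weak external field}\label{ss.field}

\begin{proposition}\label{p.field}
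Let $f,g$ be test functions and $\eta:=N^{-2}f(\cdot/N)$. For $n\geq n_0(N)$ there is a coupling $(\phi_f,\phi_0)$ of $\mu^\eta_{B_n}$ and $\mu_{B_n}$, not depending on $g$, such that $w:=\phi_f-\phi_0$ satisfies
\begin{gather}
|w(x)-w(y)|\leq C(|x-y|/N)^\alpha\quad\text{for all }x,y,\text{ almost surely},\label{eq:w1}\\
\big|\E\langle g,w\rangle_N-N^{d-2}\Cov(\langle f,\phi_0\rangle_N,\langle g,\phi_0\rangle_N)\big|\leq CN^{-\alpha}.\label{eq:w2}
\end{gather}
Here $C$ and $n_0$ depend on $f,g$ only through bounds on their suprema and supports. Moreover,
\begin{equation}\label{eq:laplace}
N^{2-d}\ln\E\exp\big(N^{d-2}\langle f,\phi\rangle_N\big)\longrightarrow\cE(f,f)/2\ab.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:lin} and the Poincar\'e inequality, the dynamics in $B_n$ with zero boundary condition contracts exponentially. Starting it at time $-\infty$ with the fields $\eta$ and $0$ and the same noise gives jointly stationary solutions $X$ and $X'$. We let $(\phi_f,\phi_0)$ be their values at time $0$. The difference is $w(t)=\int_{-\infty}^tP_{s,t}\eta\,ds$, so \eqref{eq:nash} gives
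\[
|w(t,x)|\leq C(1+|x|/N)^{2-d}.
\]
This proves \eqref{eq:w1} if $|x-y|\geq N$. For $n$ large it also proves \eqref{eq:w1} if $B(x,N)\not\subset B_n$.

In the remaining case put $\rho:=(N|x-y|)^{1/2}$. The function $u(t):=w(t)-\int_{-\rho^2}^tP_{s,t}\eta\,ds$ solves the homogeneous equation for $t\in(-\rho^2,0]$, and $|u-w|\leq C\rho^2/N^2$. Now \eqref{eq:holder} yields \eqref{eq:w1}. By stationarity the bound holds at all times.

Let $\a_0:=V''(\nabla X')$. By \eqref{eq:w1} and \eqref{eq:V}, we have $|\a-\a_0|\leq CN^{-\alpha}$ on all edges and at all times. Let $w_0$ be the stationary solution of $\partial_tw_0=\nabla\cdot\a_0\nabla w_0+\eta$. The Helffer--Sj\"ostrand representation \cite{NS,GOS} states that $\E\langle g,w_0\rangle_N$ is the covariance term in \eqref{eq:w2}. The difference $v:=w-w_0$ solves
\[
\partial_tv=\nabla\cdot\a_0\nabla v+\nabla\cdot(\a-\a_0)\nabla w.
\]
Test the equations for $w$ and $v$ against $w$ and $v$ respectively, and use stationarity. This gives
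\[
\E\|\nabla w\|_2^2\leq C(\eta,G\eta)\leq CN^{d-2},\qquad \E\|\nabla v\|_2^2\leq CN^{-2\alpha}N^{d-2}.
\]
Since $|\langle g,v\rangle_N|\leq CN^{-(d-2)/2}\|\nabla v\|_2$, we obtain \eqref{eq:w2}.

Finally, the derivative in $s$ of $N^{2-d}\ln\E\exp(sN^{d-2}\langle f,\phi_0\rangle_N)$ is $\E\langle f,\phi_{sf}\rangle_N$. As $\phi_0$ is centered, \eqref{eq:w2} shows that it equals $sN^{d-2}\Var\langle f,\phi_0\rangle_N+O(N^{-\alpha})$. Integrate over $s\in[0,1]$ and let $n\to\infty$, using the uniform bounds on exponential moments. Then \eqref{eq:NS} gives \eqref{eq:laplace}.
\end{proof}

\subsection{The lower bound}
Fix $0<\ep<M-1$. Let $u\in C_c^\infty(\R^d)$ satisfy $u\leq-\gamma-2\ep$ on $[-1-\ep,1+\ep]^d$, and put $f:=-\ab\Delta u$. Then $\cE(f,g)/\ab=\int gu$ for every $g$. Set $I:=\cE(f,f)/\ab=\ab\int|\nabla u|^2$.

We use the coupling above with $n=n(N)$ very large. By weak convergence and uniform integrability, we may assume that the probabilities and moments considered below differ negligibly under $\mu_{B_n}$ and $\mu$. In particular, $\mu_{B_n}(\cD_N)\leq2\P[\cD_N]$.

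By \eqref{eq:BL}, both $\langle g,\phi_f\rangle_N$ and $\langle g,\phi_0\rangle_N$ have variance $O(N^{2-d})$. Together with \eqref{eq:w2} and \eqref{eq:NS}, this shows that $\langle g,w\rangle_N\to\int gu$ in probability for each test function $g$. Similarly, $\langle f,\phi_f\rangle_N\to I$. The equicontinuity \eqref{eq:w1} upgrades the first convergence to
\[
\max_{x\in B_{MN}}|w(x)-u(x/N)|\longrightarrow0\quad\text{in probability.}
\]
Thus, with probability tending to one, the set $\{\phi_f\geq h\}\cap B_{(1+\ep)N}$ is contained in $\{\phi_0\geq h_*+\ep\}$. By Proposition \ref{p.sub} and a union bound, the latter set joins $B_N$ to $\partial B_{(1+\ep)N}$ with probability tending to zero. Hence $\P[\phi_f\in\cD_N]\to1$. By \eqref{eq:laplace},
\[
\mu_{B_n}(\cD_N)=\E\big[e^{N^{d-2}\langle f,\phi_0\rangle_N}\big]\,\E\big[e^{-N^{d-2}\langle f,\phi_f\rangle_N}\1_{\{\phi_f\in\cD_N\}}\big]\geq e^{-(I/2+o(1))N^{d-2}}.
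\]
Optimizing over $u$ and letting $\ep\to0$ gives the lower bound in Theorem \ref{t.disc}.

\subsection{The upper bound}
Fix $\ep<\min(\gamma,1)/4$ and a large number $K$. Choose a probability measure $m$ on $\partial[-1,1]^d$ with $\cE(m,m)\leq(1+\ep)/\capa$, whose density is constant on the cells of some dyadic partition of the faces. It is obtained by truncating and averaging the density of the equilibrium measure.

Refine the partition to cells $b$ of a small dyadic side $\sigma$. On each cell, stack cubes of side $\sigma$ outside $[-1,1]^d$ until they reach the height $M-1$. We call this stack a \emph{column}. We identify cubes and columns with the lattice points of their dilations by $N$.

Put $L:=\lfloor N^{1/(d+2)}\rfloor$. Let $\mathcal G$ be the set of fields with the following two properties.
\begin{itemize}
\item At level $h_*-\ep$, existence holds at scale $L$ and uniqueness holds at scale $2L$ around every point of $B_{(M+2)N}$.
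\item The average of the field on each cube of each column lies in $[-\ep,\ep]$.
\end{itemize}
By Theorem \ref{t.lu} and \eqref{eq:BL}, $\P[\mathcal G]\to1$. The function
\[
F(\phi):=\inf_{\phi'\in\mathcal G}\|\nabla(\phi-\phi')\|_{\ell^2(B_{(M+3)N})}
\]
is $1$-Lipschitz and has median zero. Therefore
\begin{equation}\label{eq:superexp}
\P[F^2\geq KN^{d-2}]\leq Ce^{-cKN^{d-2}},
\end{equation}
where $c$ depends only on $V$.

Suppose that $\phi\in\cD_N$ and $F(\phi)^2<KN^{d-2}$. Write $\phi=\phi'+w$ with $\phi'\in\mathcal G$ and $\|\nabla w\|^2_{\ell^2(B_{(M+3)N})}\leq KN^{d-2}$. Call a column \emph{low} if the average of $\phi$ on one of its cubes is at most $-\gamma+4\ep$. We show that most columns are low.

Consider the lattice lines running along the columns. Discard those within distance $L+1$ of an edge of their face. Discard also those containing a point $x$ of the column such that $w$ oscillates by more than $\ep$ on $B(x,6L)$. Such a ball contains an edge with $|\nabla w|\geq c\ep/L$. Hence we discard at most $CK\ep^{-2}L^{d+1}N^{d-2}=o(N^{d-1})$ lines.

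Along a remaining line, the clusters given by existence at consecutive points are linked by uniqueness. This produces a path in $\{\phi'\geq h_*-\ep\}$ from $B_N$ to $\partial B_{MN}$, within distance $6L$ of the part of the line lying in the column. Since $\phi\in\cD_N$, we have $w<-\gamma+\ep$ somewhere on this path. So $w\leq-\gamma+2\ep$ at some point of the line in the column.

If the column is not low, the average $w_Q$ of $w$ on each of its cubes $Q$ exceeds $-\gamma+3\ep$. The one-dimensional Sobolev inequality and the Poincar\'e inequality give
\[
\sum_{\text{lines }l}\ \max_{l\cap Q}|w-w_Q|^2\leq C\sigma N\,\|\nabla w\|^2_{\ell^2(Q)}.
\]
Summing over the cubes, at most $CK\sigma\ep^{-2}N^{d-1}$ remaining lines lie in columns that are not low. If $\sigma$ is small and $N$ is large, the cells of these columns therefore have $m$-measure at most $\ep$.

In each low column choose a cube $Q_b$ with average at most $-\gamma+4\ep$, and put $f:=\sum_bm(b)\sigma^{-d}\1_{Q_b}$. For $N$ large,
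\[
\langle f,\phi\rangle_N\leq-t,\qquad t:=(\gamma-4\ep)(1-2\ep).
\]
The Euclidean projection onto $[-1,1]^d$ does not increase distances, and it maps $f\,dx$ to a measure bounded by $m$. Hence $\cE(f,f)\leq\cE(m,m)$. The function $f$ ranges over a finite set which does not depend on $N$. Chernoff's bound with \eqref{eq:laplace}, combined with \eqref{eq:superexp}, yields
\[
\limsup_{N\to\infty}N^{2-d}\ln\P[\cD_N]\leq-\min\Big(cK,\ \frac{\ab\,t^2\capa}{2(1+\ep)}\Big).
\]
Letting $K\to\infty$ and $\ep\to0$ completes the proof of Theorem \ref{t.disc}.\qed

\section{A multiscale representation of the interface}\label{s.rep}

Section \ref{ss.rep} writes $\phi$ as a function of independent blocks of noise. Section \ref{ss.res} compares the resampling of blocks with a change of level, and deduces the subcritical bound used above.

\subsection{Construction}\label{ss.rep}
Put $J:=2^d$. For $n\geq0$, $L:=2^n$ and $v\in\{0,2L\}^d$, consider the cubes
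\[
v+4Lu+\{1,\dots,4L-1\}^d,\qquad u\in\Z^d.
\]
We call them \emph{blocks of generation $n$}, and denote blocks by $Q_i$. Each block receives independent Brownian motions $Z_i=(W_t(x))_{x\in Q_i,\,t\leq L^3}$.

The \emph{sweep} $(n,v)$ runs the dynamics \eqref{eq:lang} with $\eta=0$ for time $L^3$ in all the corresponding cubes. These cubes are pairwise non-adjacent, so the sweep preserves $\mu$ by the DLR equations. Let $R_n$ be the composition of the $J$ sweeps of generation $n$ in a fixed order. Set $\Psi_n:=R_0\circ R_1\circ\dots\circ R_n$.

For a block of generation $n$, let $\widehat Q_i$ be the $8J2^n$-neighborhood of $Q_i$. Its diameter is at most $\ell_n:=20J2^n$. Each site lies in a bounded number of the sets $\widehat Q_i$ of each generation. A sweep of generation $m$ transmits information over a distance at most $4\cdot2^m$. Hence $\Psi_n(\psi)(x)$ depends on $Z_i$ only if $x\in\widehat Q_i$.

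Suppose that we apply some sweeps, with the same noise, to two initial configurations. By \eqref{eq:lin} and the maximum principle, the final difference is the image of the initial difference by a stochastic matrix $\Pi$, which depends on the two trajectories. The Jacobian of the composition has the same form.

\begin{lemma}\label{l.spread}
There is $\kappa=\kappa(d)>0$ with the following property. If the sequence starts with at most $J$ arbitrary sweeps, followed by the $J$ sweeps of generation $n$, then all entries of $\Pi$ are at most $C2^{-\kappa n}$.
\end{lemma}

\begin{proof}
The matrix $\Pi_0$ of a single sweep satisfies $\Pi_0(x,y)\leq C(1+|x-y|)^{-1}$. Indeed, this is trivial if $x$ is frozen. It follows from \eqref{eq:nash} if $x$ and $y$ are in the same cube. If $y$ is on the boundary of the cube of $x$, it follows from Duhamel's formula and the time integral of \eqref{eq:nash}. The other entries vanish.

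Fix a site $z$. Put $L:=2^n$, $\kappa:=\frac12(d+1)^{-2J}$, $r_0:=L^\kappa$ and $r_{j+1}:=r_j^{d+1}$. We may assume that $r_0\geq2$. The bound on $\Pi_0$ gives
\[
\Pi_0\1_{B(z,r_j)}\leq\1_{B(z,r_{j+1})}+C/r_0.
\]
So after $j\leq2J$ sweeps, the image of $\1_{\{z\}}$ is at most $\1_{B(z,r_j)}+Cj/r_0$, and $r_j\leq\sqrt L$.

One of the sweeps of generation $n$ has a cube containing $B(z,L-1)$. By the Poincar\'e inequality in that cube, this sweep maps $\1_{B(z,r_j)}$ to a function bounded by $CL^{d/2}e^{-cL}$. Later sweeps do not increase the supremum.
\end{proof}

\begin{proposition}\label{p.rep}
There exist $\beta\in(0,1)$ and fields $\phi$, $(\phi^n)_{n\geq0}$, which are functions of $(Z_i)$, with the following properties.
\begin{enumerate}
\item The field $\phi$ has law $\mu$, and $\phi^n$ is its conditional expectation given the blocks of generation at most $n$.
\item The variables $\phi(x)$ and $\phi^n(x)$ depend on $Z_i$ only if $x\in\widehat Q_i$. If $Q_i$ has generation $m$, a Cameron--Martin shift of $Z_i$ of norm $t$ changes them by at most $C2^{-\beta m}t$.
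\item Each of these fields is positively associated.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\phi^n(x):=\int\Psi_n(\psi)(x)\,\mu(d\psi)$ and $\phi:=\limsup\phi^n$. Since the sweeps preserve $\mu$, the sequence $\phi^n(x)$ is a martingale bounded in $L^2$.

By Lemma \ref{l.spread}, the gradient $\nu$ of $\psi\mapsto\Psi_n(\psi)(x)$ is a probability vector with entries at most $C2^{-\kappa n}$. Hence $(\nu,G\nu)\leq C(\rho^22^{-\kappa n}+\rho^{2-d})$ for every $\rho\geq1$. Let $\psi$ have law $\mu$ and be independent of the blocks. Then \eqref{eq:BL} shows that $\Psi_n(\psi)(x)-\phi^n(x)\to0$ in $L^2$. As $\Psi_n(\psi)$ has law $\mu$, this proves (1).

For (2), shift $Z_i$ by $\int_0^\cdot k$. At the end of the sweep containing $Q_i$, the two runs differ by $w=\sqrt2\int_0^TP_{s,T}k(s)\,ds$, where $T=8^m$. The operator $P_{s,T}$ is a contraction of $\ell^2$. By \eqref{eq:nash}, its norm from $\ell^2$ to $\ell^\infty$ is at most $C(1+T-s)^{-d/4}$. Its norm from $\ell^2$ to $\ell^8$ is therefore at most $C(1+T-s)^{-3d/16}$. This is square integrable in $s$, so $\|w\|_8\leq Ct$.

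The final difference at $x$ is $\sum_y\nu(y)w(y)$ for a probability vector $\nu$. Lemma \ref{l.spread}, applied to generation $m-1$ when $m\geq1$, gives $\|\nu\|_\infty\leq C2^{-\kappa m}$. H\"older's inequality bounds the difference by $\|\nu\|_\infty^{1/8}\|w\|_8$. This proves (2) with $\beta=\kappa/8$.

For (3), replace the Brownian motions by their polygonal interpolations. By \eqref{eq:lin} and the maximum principle, $\phi^n(x)$ becomes a nondecreasing function of finitely many independent increments. Positive association follows from Harris' inequality and passes to the limit.
\end{proof}

Write $\phi^\infty:=\phi$. Gaussian concentration gives, for $n<m\leq\infty$,
\begin{equation}\label{eq:conc}
\P[|\phi^m(x)-\phi^n(x)|>t]\leq2\exp(-ct^24^{\beta n}).
\end{equation}
In particular, for fixed $K$ and $\ep$, all large $n$ and all $z$,
\begin{equation}\label{eq:transfer}
\P\Big[\max_{B(z,2^{Kn})}|\phi-\phi^n|>\ep\Big]\leq\exp(-2^{\beta n}).
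\end{equation}
The field $\phi^n$ has range of dependence at most $\ell_n$, so \eqref{eq:conc} also shows that $\mu$ is mixing.

\subsection{Resampling and sprinkling}\label{ss.res}

\begin{lemma}\label{l.res}
Let $X$ be $\phi$ or $\phi^n$, and let $A$ be an increasing event depending on finitely many sites. Let $I$ be a set of blocks of generation at least $m$, and let $U\supset\bigcup_{i\in I}\widehat Q_i$. For $0<\ep\leq2^{-\beta m}$ and either sign,
\[
\E\Var\big(\1_A(X)\mid(Z_j)_{j\notin I}\big)\leq C2^{-\beta m}\ep^{-1}\,\big|\P[X\pm\ep\1_U\in A]-\P[X\in A]\big|.
\]
\end{lemma}

\begin{proof}
By Proposition \ref{p.rep}(2), a shift of $(Z_i)_{i\in I}$ of norm $t$ changes $X$ by at most $C2^{-\beta m}t\1_U$. Condition on the other blocks. Then apply \eqref{eq:borell} to $A$ or to its complement, with $t=\ep2^{\beta m}/C$.
\end{proof}

The next proof adapts the method of Muirhead \cite{Mui} to this representation.

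\begin{proposition}\label{p.sub}
For $h>h_*$, we have $\P[0\lra\partial B_R\inn\omega_h]\leq Ce^{-R^c}$.
\end{proposition}

\begin{proof}
Denote this probability by $\theta_R(h)$. Put $\theta_0:=1$ and $\bar\theta_R:=R^{-1}\sum_{j<R}\theta_j$. Given the rest of the field, $\phi(x)$ has a bounded continuous density. So if each site has its own level, the probability is a $C^1$ function of these levels. Let $-\pi_x\leq0$ be its partial derivatives at the constant level $h$. Then $-\theta_R'=\sum_x\pi_x$. Letting $\ep\to0$ in Lemma \ref{l.res}, we get for a block of generation $m$
\[
\E\Var\big(\1_{\{0\lra\partial B_R\}}\mid(Z_j)_{j\neq i}\big)\leq C2^{-\beta m}\sum_{x\in\widehat Q_i}\pi_x.
\]

Choose $k$ uniformly in $\{1,\dots,R\}$, and explore the clusters of $\partial B_k$ in $B_R$. To examine a site $x$, reveal all blocks with $x\in\widehat Q_i$. A site is examined only if it lies on $\partial B_k$ or has a neighbor connected to $\partial B_k$. This has probability at most $C\bar\theta_R$. A block of generation $m$ is therefore revealed with probability at most $\min(1,C2^{dm}\bar\theta_R)$.

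Apply \eqref{eq:osss}, treating the blocks of generation above $m_0$ as one variable. By Lemma \ref{l.res}, its contribution vanishes as $m_0\to\infty$. With $\lambda:=\beta/d$, we obtain
\[
\theta_R(1-\theta_R)\leq C\sum_{m\geq0}\min(1,2^{dm}\bar\theta_R)\,2^{-\beta m}\,|\theta_R'|\leq C\bar\theta_R^{\,\lambda}\,|\theta_R'|.
\]
At levels above $h_*$ we have $1-\theta_R\geq\P[\phi(0)<h_*]>0$. Hence
\begin{equation}\label{eq:diff}
\theta_R(t+\ep)\leq\exp\big(-c\,\ep\,\bar\theta_R(t)^{-\lambda}\big)\qquad\text{for }t>h_*,\ \ep>0.
\end{equation}

Fix $h_0\in(h_*,h)$ and a small $s_0>0$. Choose $R_0$ with $\bar\theta_{R_0}(h_0)\leq s_0$. Define
\[
s_{k+1}:=s_k^2,\qquad h_{k+1}:=h_k+s_k^{\lambda/2},\qquad R_{k+1}:=R_k\lceil2/s_{k+1}\rceil.
\]
If $\bar\theta_{R_k}(h_k)\leq s_k$, then \eqref{eq:diff} gives $\theta_{R_k}(h_{k+1})\leq\exp(-cs_k^{-\lambda/2})\leq s_{k+1}/2$. It follows that $\bar\theta_{R_{k+1}}(h_{k+1})\leq s_{k+1}$, so these bounds hold for every $k$. For $s_0$ small, we have $h_k<h$ and $R_{k+1}\leq R_0s_k^{-6}$. Thus $\theta_R(h)\leq\exp(-c(R/R_0)^{\lambda/12})$ for $R_k\leq R\leq R_{k+1}$.
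\end{proof}

\section{Local uniqueness}\label{s.lu}

Section \ref{ss.abs} shows that sparse modifications of the configuration can be paid for by a small change of level. Sections \ref{ss.fr} and \ref{ss.init} use this to bound a disconnection probability along a sequence of scales. Sections \ref{ss.dense} and \ref{ss.end} turn that bound into Theorem \ref{t.lu}. We write $\omega^n_h:=\{\phi^n\geq h\}$, and we also allow the level $h$ to be a function.

\subsection{Absorbing sparse modifications}\label{ss.abs}

\begin{lemma}\label{l.poly}
For $h<h_*$, $r\geq1$ and $|x-y|\leq r$, we have $\P[x\lra y\inn\omega_h\cap B(x,3r)]\geq cr^{-2d^2}$.
\end{lemma}

\begin{proof}
Let $m\geq1$. Since $h<h_*$, some $u\in\partial B_m$ is joined to $0$ in $B_m$ with probability at least $cm^{1-d}$. By symmetry we may take $u_1=m$. Reflect in the hyperplane $\{x_1=m\}$ and use association. This gives $\P[0\lra2me_1\inn\omega_h\cap B_{3m}]\geq cm^{2-2d}$. Now concatenate one such connection in each direction, and open at most $d+1$ further sites to correct the parity.
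\end{proof}

\emph{Adding the link} $xy$ to a configuration means opening $x$ and $y$ and joining them by an edge. A \emph{connectivity functional} on a finite set $\Lambda$ is a function of the family of clusters in $\Lambda$ which does not decrease when a site is opened or two clusters are merged. In the next lemma, $T$ is the boundary of a box containing $S$. The random modifications are independent of each other and of the field.

\begin{lemma}\label{l.abs}
There is $c_0=c_0(d,V)>0$ with the following property. Let $r\geq\ell_n$, $0\leq s\leq r$, $h\in\R$ and $\ep,p\in(0,1]$. Put $q:=c_0\,\ep\,p\,r^{-3d}$.
\begin{enumerate}
\item[(a)] Consider a set of pairs $(x,y)$ with $B(x,r)\subset\Lambda$ and $\P[x\lra y\inn\omega_h^n\cap B(x,r)]\geq p$. Let $\omega$ be obtained from $\omega^n_h$ by adding each of these links with probability $q$. Then $\E F(\omega)\leq\E F(\omega^n_{h-\ep})$ for every connectivity functional $F$ on $\Lambda$.
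\item[(b)] Suppose that $\P[x\lra y\inn\omega_h^n\cap B(z,r)]\geq p$ for all $z$ and all $x,y\in B(z,s)$. Let $\omega$ be obtained from $\omega^n_h$ by opening each ball $B(z,s)$ with probability $q$. Then, for every deterministic set $O$,
\[
\P[S\lra T\inn\omega\cup O]\leq\P[S\lra T\inn\omega^n_{h-\ep}\cup O].
\]
\item[(c)] Suppose that $\P[B(z,s)\nlra\partial B(z,r)\inn\omega^n_h]\geq p$ for all $z$, and that $\dist(S,T)>2r$. Let $\omega$ be obtained from $\omega^n_h$ by closing each ball $B(z,s)$ with probability $q$. Then
\[
\P[S\lra T\inn\omega]\geq\P[S\lra T\inn\omega^n_{h+\ep}].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ be a level function. Let $A$ be an increasing local event for $\omega_g^n$, and let $E$ be an event depending only on $\omega^n_g\cap B(z,r)$. Denote by $I$ the set of blocks of generation at most $n$ such that $\widehat Q_i$ meets $B(z,r)$. The event $E$ is independent of the other blocks. Conditionally on those blocks,
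\[
|\Cov(\1_A,\1_E)|\leq\tfrac12\E|\1_A-\P[A]|=\Var\1_A.
\]
Lemma \ref{l.res} with $U=B(z,2r)$ then gives, for $\ep'\leq1$ and either sign,
\begin{equation}\label{eq:cov}
|\Cov(\1_A,\1_E)|\leq\frac{C}{\ep'}\,\big|\P[\omega^n_{g\pm\ep'\1_U}\in A]-\P[\omega^n_g\in A]\big|.
\end{equation}

\emph{Adding one link.} Suppose that $g\leq h$ and that $A=\{F>t\}$, where the functional $F$ may incorporate other, deterministic, modifications. Let $A^{xy}$ be the event that $A$ holds after adding the link $xy$. Let $E$ be the event that $x\lra y$ in $\omega^n_g\cap B(z,r)$, where $z=x$ in case (a). On $E$, the events $A$ and $A^{xy}$ coincide. By association, $\P[A\cap E]\geq\P[A^{xy}]\,\P[E]$. So $\Cov(\1_A,\1_E)\geq p\,(\P[A^{xy}]-\P[A])$, and \eqref{eq:cov} gives
\begin{equation}\label{eq:link}
\P[A^{xy}]-\P[A]\leq\frac{C}{p\,\ep'}\big(\P[\omega^n_{g-\ep'\1_U}\in A]-\P[\omega^n_g\in A]\big).
\end{equation}
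Integrate over $t$. We see that adding the link with probability at most $p\ep'/C$ increases $\E F$ by no more than lowering the level by $\ep'$ on $U$ does.

To prove (a), treat the links one at a time. At each step, condition on the links not yet treated, and replace the current link by a lowering of the level. Each site lies in at most $Cr^{2d}$ of the sets $U$. With $\ep'=\ep/(Cr^{2d})$, the level thus stays in $[h-\ep,h]$.

\emph{Opening one ball.} Suppose that opening $B(z,s)$ creates a path from $S$ to $T$. Then so does adding the link between the first and last visits of this path to the ball. The gain in probability is therefore bounded by the sum of \eqref{eq:link} over at most $Cr^{2d}$ pairs. Only finitely many balls matter, and we conclude (b) as before with $\ep'=\ep/(Cr^d)$.

\emph{Closing one ball.} Suppose that $g\geq h$. Let $A$ be the event $S\lra T$, possibly with some deterministic sites closed. Let $A^-$ be the same event with $B(z,s)$ closed as well. Put $E:=\{B(z,s)\nlra\partial B(z,r)\inn\omega^n_g\}$.

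On $E$, an open path visiting $B(z,s)$ has diameter at most $2r$. So $A$ and $A^-$ coincide on $E$. As $E$ is decreasing, association gives $-\Cov(\1_A,\1_E)\geq p\,(\P[A]-\P[A^-])$. Using \eqref{eq:cov} with the sign $+$ and treating the balls one at a time proves (c).
\end{proof}

\subsection{Disconnection for a finite-range field}\label{ss.fr}
By the $\tau$-thinning of a configuration we mean the configuration obtained by closing each site independently with probability $\tau$.

\begin{lemma}\label{l.fr}
Fix $n$, $t$ and $\tau\in(0,1)$, and assume that $\inf_x\P[\phi^n(x)\geq t]>0$. Assume also that in the $\tau$-thinning of $\omega^n_t$ we have $\sup_x\P[B(x,\rho)\nlra\infty]\to0$ as $\rho\to\infty$. Then, for each $\ep\in(0,1]$,
\[
\P[B_r\nlra\partial B_R\inn\omega^n_{t-2\ep}]\leq Ce^{-cr^{d-1}}\qquad\text{for all }R>r\geq1.
\]
\end{lemma}

\begin{proof}
Write $\ell:=\ell_n$. By association, a ball of fixed radius is entirely open with probability bounded below. So Lemma \ref{l.abs}(b) applies to balls of any fixed radius $s\geq\ell$.

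Let $q_1$ be the probability that it provides for $s=\ell+2$. Put $b:=\min(1,\ln(1-q_1)/\ln\tau)$, and choose $\delta$ with $2\delta^{b/2}\leq1/16$. Choose $\rho$ such that the supremum in the statement is at most $\delta$. Let $q_2$ be the probability provided for $s=\rho+\ell+2$.

Now open each \emph{small ball} $B(z,\ell+2)$ with probability $q_1$, and each \emph{seed} $B(x,\rho+\ell+2)$ with probability $q_2$. By two applications of Lemma \ref{l.abs}(b), it suffices to prove the bound for $\omega_t^n$ enlarged in this way.

We maintain a family of sets called \emph{groups}. Initially there are two groups, $S:=B_r$ and $T:=\{|x|\geq R\}$. Each group will be connected in the enlarged configuration once $S$ and $T$ are contracted to points. The group containing $S$ is the \emph{source}. We stop when it also contains $T$.

Every site examined so far will lie within distance one of a group. Let $D$ be the finite set of sites at distance more than $\ell+1$ from all groups. To examine a site, we reveal the blocks on which it depends. These blocks do not affect $D$. So, given the history, $\omega^n_t\cap D$ has its original law.

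Each site of $D$ with a neighbor outside $D$ is within distance $\ell+2$ of some group, and we assign it to one such group. For a ball $B$, let $\cC(B)$ be the union of the clusters of $\omega^n_t\cap D$ meeting $B$. Let $N_1(B)$ be the number of sites of $\cC(B)$ assigned to the source, and $N_2(B)$ the number assigned to other groups. We override these definitions by setting $N_1(B):=\infty$ if $B$ is within distance $\ell+1$ of the source, and $N_2(B):=\infty$ if it is within distance $\ell+1$ of another group.

Take $B=B(x,\rho)$. If both numbers are finite, then $B\subset D$, and closing the counted sites separates $B$ from infinity. Association therefore gives, conditionally on the history,
\[
\E[\tau^{N_1(B)}]\;\E[\tau^{N_2(B)}]\leq\E[\tau^{N_1(B)+N_2(B)}]\leq\delta.
\]
Move $x$ along a path from $S$ to $T$. The first factor vanishes at the start and the second vanishes at the end. So the path contains a \emph{midpoint} $x$, determined by the history, such that $B=B(x,\rho+1)$ satisfies $\E[\tau^{N_j(B)}]\leq\sqrt\delta$ for both $j=1$ and $j=2$.

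There are $(2r+1)^{d-1}$ disjoint parallel segments from $S$ to $T$. We treat them in turn. On each one, find a midpoint $x$ and look at the seed centered at $x$. If the seed was not opened, go on to the next segment. If it was, perform the following \emph{step}.

Explore $\cC(B)$ for $B=B(x,\rho+1)$, and declare $B\cup\cC(B)$ a new group. Look at the small balls centered at the assigned sites of $\cC(B)$. None of them has been looked at before, since these sites lie in $D$. Merge the new group with every group met by the seed or by one of these small balls that was opened.

The step is \emph{successful} if the new group merges with the source and with at least one other group. By Jensen's inequality, its conditional probability of failure is at most
\[
\sum_{j=1,2}\E[(1-q_1)^{N_j(B)}]\leq\sum_{j=1,2}\E[\tau^{N_j(B)}]^b\leq1/16.
\]
A success lowers the number of groups by at least one, and a failure raises it by at most one. There are at least two groups until we stop. So if we have not stopped after $k$ steps, at least $k/2$ of them have failed. This has probability at most $2^k16^{-k/2}=2^{-k}$.

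Finally, each segment leads to a step with conditional probability $q_2$. Hence the segments allow $cr^{d-1}$ steps, except with probability $Ce^{-cr^{d-1}}$.
\end{proof}

\subsection{Disconnection along a sequence of scales}\label{ss.init}

\begin{proposition}\label{p.init}
For $h<h_*$ and every integer $K\geq2$,
\[
\liminf_{r\to\infty}\,r^{dK}\,\P[B_r\nlra\partial B_{r^K}\inn\omega_h]=0.
\]
\end{proposition}

\begin{proof}
Suppose on the contrary that
\begin{equation}\label{eq:absurd}
\P[B_r\nlra\partial B_{r^K}\inn\omega_h]\geq cr^{-dK}\qquad\text{for all large }r.
\end{equation}
Put $\ep:=\min(1,(h_*-h)/10)$ and $t_j:=h+j\ep$. We claim that the following holds for every large enough $n_0$. For all large $R$, all $t\in[t_2,t_7]$, and $S=B(x,\rho)$, $T=\partial B(x,R)$ with $\rho\leq R/2$,
\begin{equation}\label{eq:interp}
\P[S\lra T\inn\omega^{n_0}_{t+\ep}]-e^{-R^c}\leq\P[S\lra T\inn\omega_t]\leq\P[S\lra T\inn\omega^{n_0}_{t-\ep}]+e^{-R^c}.
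\end{equation}

Let $n$ be large, and put $s:=\ell_{n+1}$, $r:=s^K$ and $\ep_n:=2^{-\beta n/2}$. Combine \eqref{eq:transfer} with Lemma \ref{l.poly} at level $t_9$, and with \eqref{eq:absurd}. This shows that the probability hypotheses of Lemma \ref{l.abs}(b) and (c) hold for $\phi^n$ at all levels in $[t_1,t_8]$, with $p=2^{-Cn}$. Used with $\ep_n$ in place of $\ep$, that lemma provides a probability $q\geq2^{-Cn}$.

Reveal the blocks of generation $n+1$ one by one. This writes $\phi^{n+1}-\phi^n$ as a sum of martingale increments, the one for block $i$ being supported in $\widehat Q_i$. Let $C_0$ bound the overlap of these sets. Call a block \emph{bad} if its increment exceeds $\ep_n/C_0$ in absolute value at some site. By Gaussian concentration, given the past, a block is bad with probability at most $C2^{dn}\exp(-c2^{\beta n})\leq q$.

Thus, conditionally on $\phi^n$, the bad blocks are dominated by independent trials of probability $q$. Each $\widehat Q_i$ lies in the ball of radius $s$ around the center of $Q_i$, and these centers are distinct. Outside the balls of the bad blocks we have $|\phi^{n+1}-\phi^n|\leq\ep_n$. If $r\leq R/8$ and $t\pm\ep_n\in[t_1,t_8]$, Lemma \ref{l.abs} now gives
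\[
\P[S\lra T\inn\omega^n_{t+2\ep_n}]\leq\P[S\lra T\inn\omega^{n+1}_t]\leq\P[S\lra T\inn\omega^n_{t-2\ep_n}].
\]
Choose $n_0$ with $\sum_{n\geq n_0}2\ep_n\leq\ep/2$. Iterate these inequalities from $n_0$ up to the largest $n_1$ such that $\ell_{n_1}^K\leq R/8$. Then compare $\phi^{n_1}$ with $\phi$ on $B(x,R)$ by \eqref{eq:transfer}, with precision $\ep/2$. This proves \eqref{eq:interp}.

The law of $\phi(0)$ has full support. By \eqref{eq:conc}, we may therefore also assume that $\P[\phi^{n_0}(x)\geq t_5]$ is bounded away from $0$ and $1$. Apply Lemma \ref{l.abs}(c) with $s=0$ and $r=\ell_{n_0}$, then \eqref{eq:interp} with $t=t_7$, and let $R\to\infty$. We find $\tau>0$ such that, in the $\tau$-thinning of $\omega^{n_0}_{t_5}$,
\[
\P[B(x,\rho)\nlra\infty]\leq\P[B_\rho\nlra\infty\inn\omega_{t_7}].
\]
The right side tends to zero as $\rho\to\infty$, because $t_7<h_*$ and $\mu$ is ergodic. Lemma \ref{l.fr} now bounds the disconnection probability in $\omega^{n_0}_{t_3}$. By \eqref{eq:interp} with $t=t_2$, we get $\P[B_r\nlra\partial B_{r^K}\inn\omega_{t_2}]\leq Ce^{-r^c}$. Since $h<t_2$, this contradicts \eqref{eq:absurd}.
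\end{proof}

\subsection{Dense clusters}\label{ss.dense}
Fix $h<h_*$. From now on, $t_j:=h+j\ep$, where $\ep\leq1$ is chosen so that $t_5<h_*$. Put $C_1:=2d^2+3d$ and $K:=C_1+2d+3$. Let $r\to\infty$ along a sequence given by Proposition \ref{p.init} at level $t_5$. Set $R:=\lfloor r^K/4\rfloor$, and define $n$ by $\ell_n\leq r<2\ell_n$.

A set is \emph{dense near $z$} if it meets $B(x,r)$ for every $x\in B(z,R/8)$. Consider the following events.
\begin{enumerate}
\item[(G1)] Some cluster of $\omega^n_{t_3}\cap B(z,2R)$ meets $B(x,r)$ for every $x\in B(z,R/4)$.
\item[(G2)] Any two clusters of $\omega^n_{t_3}\cap B(z,4R)$ that are dense near $z$ are connected in $\omega^n_{t_2}\cap B(z,4R)$.
\end{enumerate}

\begin{lemma}\label{l.dense}
The probabilities of {\rm(G1)} and {\rm(G2)} tend to one, uniformly in $z$.
\end{lemma}

\begin{proof}
We use links between sites of $B(z,R)$ at distance at most $3r$. By Lemma \ref{l.poly} and \eqref{eq:transfer}, Lemma \ref{l.abs}(a) applies to them, with radius $9r$, at all levels up to $t_4$. A change of level by $\ep'$ pays for adding each link with probability $c\ep'r^{-C_1}$.

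\emph{Proof for} (G1). The indicator of (G1) is a connectivity functional. It therefore suffices to prove (G1) for $\omega^n_{t_4}$ with links added with probability $q=c\ep r^{-C_1}$.

Call a cluster of $\omega^n_{t_4}\cap B(z,2R)$ \emph{long} if it meets $\partial B(z,2R)$. By the choice of $r$, a union bound and \eqref{eq:transfer}, with probability tending to one every ball $B(x,r)$ with $x\in B(z,R)$ meets a long cluster. Fix such a configuration.

Add the links in $k:=\lceil\log_2|B_{2R}|\rceil$ rounds, each with probability $q/k$. A \emph{class} is a maximal union of long clusters connected by the links added so far between long clusters. Put $\Lambda_j:=B(z,R-j\lfloor R/2k\rfloor)$. Let $U_j$ be the number of classes meeting $\Lambda_j$ after $j$ rounds.

Suppose that after $j$ rounds at least two classes meet $\Lambda_{j+1}$, and let $\cC$ be one of them. Both classes meet every sphere centered at $z$ between $\Lambda_{j+1}$ and $\partial\Lambda_j$. Such a sphere is $*$-connected, and each of its sites is within distance $r$ of some class. So it contains a site $x$ such that $B(x,r+1)$ meets both $\cC$ and another class.

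Taking spheres at spacing $3r$, we find $cR/(kr)$ distinct potential links in $\Lambda_j$ between $\cC$ and other classes. The next round adds none of them with probability at most $\exp(-cqR/(k^2r))$. Take a union bound over classes and rounds. With probability tending to one, every such class merges with another class meeting $\Lambda_j$. Then $U_{j+1}\leq\max(1,U_j/2)$ for every $j$. Hence $U_k=1$, which implies (G1).

\emph{Proof for} (G2). Let $\Lambda:=B(z,4R)$. Consider the connectivity functional
\[
F:=\sum_\cC(|\cC|/|\Lambda|)^2\in[0,1],
\]
where the sum is over the clusters in $\Lambda$. Put $m:=r^{2d+1}$ and $\ep':=\ep/m$.

Two distinct clusters that are dense near $z$ each have volume at least $c(R/r)^d$. Merging them increases $F$ by at least $cr^{-2d}$. There are also at least $c(R/r)^d$ potential links between them. By the choice of $K$, one of these is added with probability at least $1/2$ when links have probability $c\ep'r^{-C_1}$.

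If (G2) fails, then $\omega^n_t\cap\Lambda$ has two such clusters for every $t\in[t_2,t_3]$. For these $t$, Lemma \ref{l.abs}(a) gives
\[
\E F(\omega^n_{t-\ep'})-\E F(\omega^n_t)\geq cr^{-2d}\,\P[\text{(G2) fails}].
\]
Summing over $t=t_3-j\ep'$ for $0\leq j<m$ yields $\P[\text{(G2) fails}]\leq C/r$.
\end{proof}

\subsection{Proof of Theorem \ref{t.lu}}\label{ss.end}
Fix a large $r$ in the above sequence, and then a large number $H\geq|h|+2$. Put $\Delta:=\lfloor R/8\rfloor$. The \emph{cell} of $z\in\Delta\Z^d$ is $z+[0,\Delta)^d$. Adjacency in $\Delta\Z^d$ is understood after rescaling. We call $z$ \emph{good} if (G1) and (G2) hold, together with
\[
\text{(G3)}\quad\max_{B(z,4R)}|\phi^n|\leq H,\qquad\qquad\text{(G4)}\quad\max_{B(z,4R)}|\phi-\phi^n|\leq\ep.
\]
If $z$ is good, the cluster given by (G1) meets the cell of $z$. If $z$ and $z'$ are good and $*$-adjacent, both their clusters are dense near $z$. By (G2) and (G4), they are connected in $\omega_{t_1}\cap B(z,4R)$.

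\emph{Step 1: bad sites form small clusters.} Put $D_k:=100R\cdot16^k$ and $\delta_k:=\frac12(k+1)^{-2}$. Call $z$ \emph{$k$-bad} if one of (G1)--(G3) fails, or if
\[
\max_{B(z,4R)}|\phi^{n+4k}-\phi^n|>\ep\sum_{j<k}\delta_j.
\]
Let $p_k$ be the supremum over $x$ of the probability that a $*$-path of $k$-bad sites goes from $B(x,D_k)$ to the complement of $B(x,2D_k)$. This event depends only on $\phi^n$ and $\phi^{n+4k}$ in $B(x,3D_k)$, and $\ell_{n+4k}\leq D_k$.

A crossing at scale $D_{k+1}$ contains two crossings at scale $D_k$. Their centers can be taken at distance at least $10D_k$ from each other, in a deterministic set of bounded size. The two events are then independent. By \eqref{eq:conc}, for $n$ large,
\[
p_{k+1}\leq C_2p_k^2+CD_{k+1}^d\exp\big(-c\ep^2\delta_k^24^{\beta(n+4k)}\big)\leq C_2p_k^2+\exp\big(-2^{\beta(n+4k)}\big),
\]
where $C_2$ depends only on $d$. By Lemma \ref{l.dense}, we may choose $r$ and $H$ so that $2C_2p_0\leq e^{-1}$. Induction then gives $2C_2p_k\leq\exp(-2^{\beta k})$.

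If $|\phi-\phi^{n+4k}|\leq\ep\delta_k$ on $B(z,4R)$, then a site $z$ which is not good is $k$-bad, because $\sum_j\delta_j<1$. We use \eqref{eq:conc} once more, with $D_k$ of order $\sqrt N$. With probability at least $1-Ce^{-N^c}$, every $*$-cluster of non-good sites meeting $B_{2N}$ has diameter at most $\sqrt N$.

\emph{Step 2: a backbone.} On this event, fill the holes of these $*$-clusters. The exterior $*$-boundary of a maximal filled cluster is connected \cite{Tim}, and it consists of good sites lying outside all the filled clusters. Two consequences follow. Any two sites of $\Delta\Z^d\cap B_{N+\Delta}$ outside the filled clusters are joined by a path of good sites in $B_{3N/2}$. Also, every path of coarse sites in $B_{N+\Delta}$ of diameter larger than $\sqrt N$ contains a site outside the filled clusters.

Put $H':=H+\ep$. For $N$ large, the following event $\mathcal A$ therefore has probability at least $1-Ce^{-N^c}$. There is a cluster $\cK$ of $\omega_{t_1}\cap B_{2N}$ such that every path in $B_N$ of diameter at least $N/10$ meets at least $N^{1/3}$ \emph{usable} cells. Here a cell is usable if it meets $\cK$ and if $|\phi|\leq H'$ on the cell and its neighboring sites.

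On $\mathcal A$, the cluster $\cK$ meets both $B_{N/4}$ and the complement of $B_{3N/4}$. This gives the existence statement.

\emph{Step 3: removing the sprinkling.} Let $\mathcal F$ be generated by the set $\{x:\phi(x)\in[-H',t_1)\}$ and by the values of $\phi$ outside this set. The event $\mathcal A$, a measurable choice of $\cK$, and the usable cells are all $\mathcal F$-measurable.

Condition on $\mathcal F$ and on the field outside a usable cell. By the DLR equations, the undetermined values in the cell have a joint density on a product of intervals $[-H',t_1)$ which is bounded below. The cell is thus contained in $\omega_h$ with conditional probability at least $c$.

Fix $x\in B_N$. Given $\mathcal F$, explore the cluster of $x$ in $\omega_h\cap B_N$, revealing one whole cell at a time. Each time a usable cell is revealed, it is entirely open with conditional probability at least $c$. In that case $x$ is connected to $\cK$ in $\omega_h\cap B_{2N}$. On $\mathcal A$, if the cluster has diameter at least $N/10$, then at least $N^{1/3}$ usable cells are revealed. So the probability that $\mathcal A$ holds and the cluster is this large without being connected to $\cK$ is at most $(1-c)^{N^{1/3}}$. A union bound over $x$ gives the uniqueness statement.

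Finally, suppose that existence and uniqueness hold at all the scales $2^kN$, $k\geq0$. Then the large clusters at successive scales are connected to each other, so $0\lra\partial B_N$ implies $0\lra\infty$. This proves the last assertion of Theorem \ref{t.lu}.\qed

\end{document}
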